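\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\def\Z{\mathbb Z}
\def\E{\mathbf E}

\begin{document}

\title{\bf Poisson suspensions and mixing\\ Hilbert space operators without eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Poisson suspension over a Sidon rank one automorphism yields a Hilbert space operator that has no eigenvalues and is mixing for a measure of full support. The measure can have any prescribed moment below the second, which is best possible. This settles a problem going back to Flytzanis and posed by Grivaux, Matheron and Menet. An operator without eigenvalues can even model every aperiodic ergodic automorphism. A further tower construction gives a frequently hypercyclic operator $B$ on a Hilbert space for which $B\oplus B$ is not frequently hypercyclic, answering a question of Bayart and Grivaux.

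Key words: {\it Sidon rank one constructions, Poisson suspensions, ergodic linear operators, point spectrum, frequent hypercyclicity.}
\end{abstract}

\section{Introduction}

A bounded operator $A$ on a separable complex Hilbert space is called ergodic (mixing) if it is an ergodic (mixing) measure-preserving transformation for some Borel probability measure $\nu$ of full support. It is frequently hypercyclic if some orbit visits every nonempty open set along a set of times of positive lower density. By Birkhoff's theorem, ergodic operators are frequently hypercyclic. If an invariant probability measure satisfies $\int\|u\|^2d\nu<\infty$, then its support lies in the closed span of the eigenvectors with unimodular eigenvalues, see \cite{Fl}, \cite{BG}, \cite{GL}.

\medskip
{\bf Theorem 1.} {\it Let $\varepsilon>0$, and let $\varphi\geq0$ be a nondecreasing function on $[0,\infty)$ with $\varphi(t)=o(t^2)$ as $t\to\infty$. There is an invertible operator $A$ on a Hilbert space that has no eigenvalues and is mixing for a measure $\nu$ of full support. Moreover,
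$$\int\varphi(\|u\|)\,d\nu<\infty,\qquad \|A^n\|\leq(1+\varepsilon|n|)^{1/2+\varepsilon},\quad n\in\Z.$$}

Whether an invariant measure forces eigenvalues without the moment hypothesis is a problem that originates in the work of Flytzanis \cite{Fl}. It is asked in \cite{GMM} whether a Hilbert space operator without eigenvalues can be ergodic, or frequently hypercyclic, or even preserve a probability measure other than $\delta_0$; see also \cite{BG}, \cite{GL}. Theorem 1 answers all three questions and shows that the second moment is the exact threshold. It also gives an ergodic operator with no nontrivial invariant Gaussian measure.

Ergodic operators without unimodular eigenvalues were known on some non-reflexive Banach spaces \cite{BG2}. On Hilbert space, the closest earlier examples are the chaotic operators \cite{Me} and the frequently hypercyclic operators \cite{GMM} with countably many unimodular eigenvalues. Their eigenvectors span the space.

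Our method comes from Ryzhikov's paper \cite{R}, where examples are built on an infinite Sidon rank one automorphism and then carried to a probability space by the Poisson suspension. Here the Sidon property gives an $L_2$ estimate for the auxiliary coordinates that exclude eigenvectors. The suspension gives mixing and makes the support of the measure a linear space.

Glasner and Weiss \cite{GW} discovered {\it universal} operators: every aperiodic ergodic automorphism of a standard probability space is isomorphic to $(A,\nu)$ for some $\nu$ of full support. Grivaux \cite{G} related universality to unimodular eigenvectors, and deduced their existence under a second moment hypothesis. That hypothesis cannot be dropped.

\medskip
{\bf Theorem 2.} {\it Some invertible universal operator on a Hilbert space has no eigenvalues.}

\medskip
The last result concerns the joint dynamics of two orbits. Bayart and Grivaux \cite{BG} asked whether $B\oplus B$ is frequently hypercyclic whenever $B$ is.

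\medskip
{\bf Theorem 3.} {\it There is a frequently hypercyclic operator $B$ on a Hilbert space such that every dense orbit of $B\oplus B$ visits each ball along a set of lower density zero. In particular, $B\oplus B$ is not frequently hypercyclic.}

\medskip
For frequently hypercyclic $B$, the sum $B\oplus B$ always has a dense orbit \cite{GP}, and the analogous question for upper density has a positive answer \cite{EEM}. The proof of Theorem 3 needs no suspension. It shares with \cite{R} the use of stages long enough to control the averages, and of a repulsion between two sets of visits. The questions above are taken from the works cited; we know of no earlier answers to them.

\section{Rank one Sidon constructions}

General Sidon constructions are described in \cite{R}. One explicit family is enough for us.

{\bf The construction.} Fix integers $r_j\geq2$, $r_j\to\infty$, whose growth will be specified in \S3. The tower of stage $j$ is
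$$X_j=E_j\sqcup TE_j\sqcup\dots\sqcup T^{h_j-1}E_j,\qquad h_1=1,\quad\mu(E_1)=1.$$
Cut it into $r_j$ columns of equal width, put $(2^i-1)h_j$ spacers over the $i$-th column, and stack the columns from left to right. In the new tower the $i$-th column starts at height $q(i,j)$, where
$$q(i,j)=(2^i-2)h_j,\qquad h_{j+1}=(2^{r_j+1}-2)h_j.$$
Thus $X_j$ lies in the lower half of $X_{j+1}$. We obtain an automorphism $T$ of the infinite measure space $X=\bigcup_jX_j$. It acts on functions by $Tf=f\circ T^{-1}$.

{\bf The Sidon property.} A sum $q(i,j)+q(i',j)$ determines the unordered pair $\{i,i'\}$. Equivalently, a nonzero difference $q(i,j)-q(i',j)$ determines the ordered pair.

Let $l<j$ and $h_j/2\leq n<h_{j+1}/2$. If $x,T^nx\in X_l$, then $n=q(i,j)-q(i',j)+d$, where $i',i$ are the numbers of their columns and $|d|<h_j/2$. So $i\neq i'$, and $n$ determines both numbers. Hence
$$\mu(T^nX_l\cap X_l)\leq\mu(X_l)/r_j\to0,\qquad n\to\infty.\eqno(2.1)$$

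Put
$$g_j=\frac{\chi_{E_j}}{\sqrt{\mu(E_j)}},\qquad P_j(z)=\frac1{\sqrt{r_j}}\sum_{i=1}^{r_j}z^{q(i,j)},\qquad P_{l,j}=P_lP_{l+1}\cdots P_{j-1}.$$
For $l<j$ the first equality below holds by construction, and the second defines $g_{l,j}$:
$$g_l=P_{l,j}(T)g_j,\qquad g_{l,j}=P_{l,j}(T)g_l.\eqno(2.2)$$
All these functions are bounded and have supports of finite measure. The next computation corresponds to the case $d=1$ of formula (4.1) in \cite{R}. What matters is that the bound does not depend on the numbers $r_k$.

\medskip
{\bf Lemma 1.} {\it $\|g_{l,j}\|_2^2=\prod_{k=l}^{j-1}(2-1/r_k)\leq2^j$.}

\medskip
Proof. We have $g_{l,j}=P_{l,j}^2(T)g_j$ and $\deg P_{l,j}^2<h_j$. The functions $T^ng_j$, $0\leq n<h_j$, are orthonormal. So $\|g_{l,j}\|_2^2$ is the sum of the squared coefficients of $P_{l,j}^2$. For $P_k^2$ this sum equals $(2r_k^2-r_k)/r_k^2$ by the Sidon property. These sums multiply, because $P_k^2$ is a polynomial in $z^{h_k}$ and $\deg P_{l,k}^2<h_k$.

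\section{Absence of eigenvalues}

Let $w(n)=c(1+\varepsilon|n|)^{-1-2\varepsilon}$, with $c$ chosen so that $\sum_{n\in\Z} w(n)=1$. Let $\mathcal H$ be the Hilbert space of arrays $u=(u_j(n),u_{l,j}(n))$, $n\in\Z$, with the norm
$$\|u\|^2=\sum_nw(n)\Big(\sum_{j\geq1}4^j|u_j(n)|^2+\sum_{1\leq l<j}4^{-j}|u_{l,j}(n)|^2\Big).$$
The shift $(Au)(n)=u(n+1)$ is invertible and satisfies the norm bound of Theorem 1. Define
$$F(x)=\big(g_j(T^nx),\ g_{l,j}(T^nx)\big),\qquad\text{so that}\quad F(Tx)=AF(x).$$

{\bf Choice of parameters.} Take $n_j$ and $C_j\geq1$ such that
$$\sum_{|n|>n_j}w(n)\leq8^{-j},\qquad\varphi(2t)\leq8^{-j}t^2+C_j\quad(t\geq0).\eqno(3.1)$$
Put $D_j=\bigcup_{|n|\leq n_j}T^nE_j$. Since $\mu(E_j)\leq1/r_{j-1}$, we can choose the numbers $r_j$ so that
$$\sum_jC_j\mu(D_j)<\infty.\eqno(3.2)$$

Call the coordinates $u_j(n)$ with $|n|\leq n_j$ {\it central}. Write $F=F'+F''$, where $F'$ consists of the central coordinates. Those with index $j$ vanish outside $D_j$. By the Borel--Cantelli lemma, $F'(x)$ has finitely many nonzero coordinates for almost every $x$. Lemma 1 gives
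$$\int\|F''\|^2d\mu\leq\sum_j4^j8^{-j}+\sum_jj\,4^{-j}2^j<\infty.\eqno(3.3)$$
Therefore $F(x)\in\mathcal H$ almost everywhere. Let $H$ be the closed linear span of the essential range of $F$. Then $H\neq0$ and $AH=H$.

\medskip
{\bf Lemma 2.} {\it The restriction of $A$ to $H$ has no eigenvalues.}

\medskip
Proof. By (2.2), the array $u=F(x)$ satisfies
$$u_l=P_{l,j}(A^{-1})u_j,\qquad u_{l,j}=P_{l,j}(A^{-1})u_l.$$
For each $n$ these are linear relations between finitely many coordinates, so they hold throughout $H$. Suppose $u\in H$ and $Au=\lambda u$, where necessarily $\lambda\neq0$ if $u\neq0$. With $p=P_{l,j}(1/\lambda)$ we get $u_l=pu_j$ and $u_{l,j}=pu_l$. Hence
$$u_l(n)^2=\big(2^ju_j(n)\big)\big(2^{-j}u_{l,j}(n)\big).$$
Both factors tend to zero as $j\to\infty$, since $\|u\|<\infty$. So all $u_l$ vanish, and then so do all $u_{l,j}$.

\section{Poisson suspensions}

{\bf Poisson measure.} Let $\mathbb D$ be the unit disc with normalized area. Let $\omega$ be the Poisson random subset of $X\times\mathbb D$ whose intensity is the product measure. This means that disjoint sets contain independent numbers of points, and each number has the Poisson law with mean equal to the measure of the set. The map $T\times Id$ moves the points of $\omega$ and preserves its law. The resulting automorphism is the Poisson suspension.

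We use two standard facts (see \cite{Roy}). First, the suspension over an automorphism $S$ is mixing if the measure of $S^nC\cap C'$ tends to zero for all sets $C,C'$ of finite measure. By (2.1), this applies to $T\times Id$. Second, since $\zeta\in\mathbb D$ has mean zero,
$$\E\Big|\sum_{(x,\zeta)\in\omega}\zeta f(x)\Big|^2=\frac12\int|f|^2d\mu\eqno(4.1)$$
for every bounded $f$ with support of finite measure.

Define, coordinate by coordinate,
$$\Phi(\omega)=\sum_{(x,\zeta)\in\omega}\zeta F(x).$$
Each coordinate is a finite sum, and $\Phi$ intertwines the suspension with $A$. Write $\Phi=\Phi'+\Phi''$, where $\Phi'$ consists of the central coordinates.

{\bf Moment estimate.} By (3.3) and (4.1), $\E\|\Phi''\|^2<\infty$. Let $\Omega_j$ be the event that $\omega$ meets $D_j\times\mathbb D$. Its probability is at most $\mu(D_j)$. So almost surely only finitely many $\Omega_j$ occur, and $\Phi\in\mathcal H$.

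Let $Z_j$ be the norm of the part of $\Phi'$ with indices at most $j$. Then $\E Z_j^2\leq4^j$. Either $\Phi'=0$, or $\|\Phi'\|=Z_j$ for the last $j$ such that $\Omega_j$ occurs. From (3.1) and (3.2),
$$\E\varphi(2\|\Phi'\|)\leq\varphi(0)+\sum_j\big(8^{-j}4^j+C_j\mu(D_j)\big)<\infty.$$
Since $\varphi(\|\Phi\|)\leq\varphi(2\|\Phi'\|)+\varphi(2\|\Phi''\|)$, we obtain $\E\varphi(\|\Phi\|)<\infty$.

{\bf The support.} Let $\nu$ be the law of $\Phi$. Let $\Phi_k$ be the finite sum over the points of $\omega$ in $X_k\times\mathbb D$. It belongs to $H$ and is independent of $\Phi-\Phi_k$.

The difference $\Phi-\Phi_k$ tends to zero in probability. Indeed, its central part is nonzero with probability at most $\mu(\bigcup_jD_j\setminus X_k)\to0$. The rest has second moment at most $\int_{X\setminus X_k}\|F''\|^2d\mu\to0$. In particular, $\nu(H)=1$.

Consider $v=\zeta_1v_1+\dots+\zeta_sv_s$, where $\zeta_i\in\mathbb D$ and the $v_i$ lie in the essential range of $F$. Repetitions are allowed, so such sums are dense in $H$. Fix $\delta>0$. For large $k$, each set $\{x\in X_k:\|F(x)-v_i\|<\delta/2s\}$ has positive measure. With positive probability $\omega$ has exactly $s$ points over $X_k$, the $i$-th lying over the $i$-th set and having its mark close to $\zeta_i$. Hence the event $\|\Phi_k-v\|<\delta$ has positive probability. For large $k$, so does the independent event $\|\Phi-\Phi_k\|<\delta$. Therefore the support of $\nu$ is $H$.

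The system $(H,\nu,A)$ is a factor of a mixing suspension, so it is mixing. Together with Lemma 2, this proves Theorem 1.

\section{Proof of Theorem 2}

We replace the rank one towers by Rokhlin towers, and provide a coordinate for each possible position in them. The use of weighted orbit sequences, with corrections on small sets to get full support, follows \cite{GW}.

{\bf Definition of the operator.} Put
$$w(t)=(1+|t|)^{-4},\qquad M_0=1,\quad m_j=16^jM_{j-1}^2,\quad M_j=m_jM_{j-1}.$$
Consider words $a=k_1\dots k_j$ with $0\leq k_i<m_i$, including the empty word. There are $M_j$ words of length $|a|=j$. Let $A$ be the shift on the space of arrays $u=(u_a(t))$, $t\in\Z$, with the norm
$$\|u\|^2=\sum_{j\geq0}M_j\sum_{|a|=j}\sum_tw(t)|u_a(t)|^2.$$
For an infinite word $\kappa=k_1k_2\dots$ and $n\in\Z$, let $v(\kappa,n)$ be the array equal to $1$ at the places
$$a=k_1\dots k_j,\qquad t=n-k_1-\dots-k_j\qquad(j\geq0),$$
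and to $0$ elsewhere. Then $Av(\kappa,n)=v(\kappa,n-1)$. Two such arrays with different $n$ have disjoint supports. Let $H$ be the closed span of those $v(\kappa,n)$ that have finite norm. Clearly $AH=H$.

Every $u\in H$ satisfies $u_a(t)=\sum_ku_{ak}(t-k)$. An eigenvector has the form $u_a(t)=c_a\lambda^t$, and finiteness of its norm forces $|\lambda|=1$. Then
$$|c_a|^2\leq m_{j+1}\sum_k|c_{ak}|^2,\qquad|a|=j.$$
So the summable sequence $M_j\sum_{|a|=j}|c_a|^2$ is nondecreasing, and must vanish. Thus $A$ has no eigenvalues on $H$.

{\bf Equivariant maps.} Let $T$ now be an aperiodic ergodic automorphism of a standard probability space $(Y,\mu)$. Let $\mathcal E$ be the linear space of measurable maps $\Phi:Y\to H$ with $\Phi\circ T=A\Phi$. It is complete for convergence in measure.

By the standard marker form of Rokhlin's lemma, there are sets $R_j$ whose return times lie between $m_j/2$ and $m_j$. Put
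$$\rho_j(y)=M_j^2\sum_tw(t)\chi_{R_j}(T^ty).$$
Outside a set of measure $O(2^{-j})$ we have $T^ty\notin R_j$ for all $|t|\leq2^{-j}m_j$. For such $y$, $\rho_j(y)=O(M_j^28^jm_j^{-3})=O(2^{-j})$. Hence $\sum_j\rho_j<\infty$ almost everywhere.

Extend a word $a$ of length $J$ to an infinite word $\kappa^a(y)$ as follows: for $j>J$, let $k_j\geq0$ be the least integer with $T^{-k_1-\dots-k_j}y\in R_j$. For a bounded measurable function $f$ set
$$\Phi_{f,a}(y)=\sum_nf(T^ny)\,v(\kappa^a(T^ny),n).$$
The terms have disjoint supports, so every coordinate is bounded by $\|f\|_\infty$. A coordinate of level $j>J$ at time $t$ vanishes unless $T^ty\in R_j$. So the levels $j>J$ contribute at most
$$\|f\|_\infty^2\sum_{j>J}\rho_j(y)\eqno(5.1)$$
to the squared norm. The levels $j\leq J$ contribute a finite amount, since $w$ is summable. The orthogonal series therefore converges in $H$, and $\Phi_{f,a}\in\mathcal E$.

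{\bf Full support is typical.} For an open ball $W\subset H$, the condition $\mu(\Phi^{-1}W)>0$ is open in $\mathcal E$. We show that it is dense. Let $W$ have center $v$ and radius $2\delta$, and let $\Phi\in\mathcal E$. Choose $v_0$ such that $Y_0=\{\|\Phi-v_0\|<\delta\}$ has positive measure and
$$v-v_0=\sum_{i=1}^sc_iA^{n_i}v(\kappa_i,0),\qquad\|v(\kappa_i,0)\|<\infty.$$

Fix $\eta>0$. Take $J$ so large that the levels $j>J$ of each $v(\kappa_i,0)$ have norm less than $\eta$, and that $\sum_{j>J}\rho_j<\eta^2$ on a set $Y_1\subset Y_0$ of positive measure. Let $a_i$ be the beginning of $\kappa_i$ of length $J$. Choose $D\subset Y_1$ of positive measure with $T^nD\cap D=\varnothing$ for $0<|n|\leq N$. Put
$$\Psi=\sum_{i=1}^sc_iA^{n_i}\Phi_{\chi_D,a_i}\in\mathcal E.$$

For $y\in D$, the arrays $\Phi_{\chi_D,a_i}(y)$ and $v(\kappa_i,0)$ differ on the levels $j\leq J$ only through terms with $|n|>N$. By (5.1), their distance is less than $3\eta$ when $N$ is large. If $\eta$ is small enough, then $\Phi+\Psi\in W$ on $D$.

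On the other hand, $\Psi\to0$ in measure as $N\to\infty$. Indeed, $\Phi_{\chi_D,a}$ is dominated coordinatewise by $\Phi_{1,a}$, and each of its coordinates is supported on a set of measure at most $\mu(D)\leq1/N$. This proves density.

{\bf Injectivity is typical.} Let $\psi(y)$ be the coordinate of $\Phi(y)$ at the empty word and time $0$. There are functions $f$ with arbitrarily small $\|f\|_\infty$ for which $\psi+f$ is injective: round $\psi$ to a fine lattice and add a sufficiently small injective function. Then $\Phi+\Phi_{f,\varnothing}$ is injective. So injective maps are dense in $\mathcal E$.

For a measurable set $C$ and $\delta>0$, consider those $\Phi$ for which $\|\chi_C-G\circ\Phi\|_1<\delta$ with some bounded continuous function $G$ on $H$. They form an open set containing all injective maps.

Let $W$ run over a countable base, $C$ over a countable dense family of sets, and $\delta$ over the numbers $1/n$. Baire's theorem gives a map $\Phi\in\mathcal E$ that generates the $\sigma$-algebra of $Y$ and whose law $\nu$ has full support. It is an isomorphism of $(T,\mu)$ onto $(A,\nu)$. Theorem 2 follows.

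\section{Proof of Theorem 3}

The operator will be a small triangular perturbation of weighted shifts on finite towers, in the manner of \cite{Me}, \cite{GMM}. One vector $x$ is made frequently hypercyclic. Every vector that visits a ball with positive lower density turns out to be essentially $a(B)x$ for a power series $a$. Commutativity then gives a linear relation between any two such vectors. Commutativity is also the obstruction in the examples of \cite{RR}, \cite{BM}, which concern ordinary hypercyclicity.

{\bf Towers and two norms.} Put $h_0=0$ and $h_j=2^{j^2}$. Integers $\ell_j<L_j$ will be chosen below; in this section $M_j=2^{\ell_j-1-j}$. Block $j\geq1$ consists of three towers of basis vectors:
$$\text{the clock }e_{j,i}\ \ (0\leq i<h_j),\qquad\text{the alarm }f_{j,i}\text{ and the wheel }c_{j,i}\ \ (0\leq i<L_j).$$
Let $V_j$ be the span of the first $j$ blocks, $V_0=0$, and let $\pi_j$ be the coordinate projection onto $V_j$.

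Define the phase $\theta_j(i)$ to be $0$ for $i<h_{j-1}$, and to be the remainder of $i-h_{j-1}$ modulo $10j+1$ otherwise. We introduce two Hilbert norms, in both of which the basis is orthogonal:
$$|e_{j,i}|=2^{-j}+\sum_{m:\ \max(i,h_{j-1})<m^2\leq h_j}m\,2^{i+1-m^2},\qquad\|e_{j,i}\|=|e_{j,i}|+32^{\theta_j(i)-2j},$$
$$|f_{j,i}|=\|f_{j,i}\|=|c_{j,i}|=\|c_{j,i}\|=\min(2^{i-j},M_j).$$
Here $m$ runs over positive integers. Let $H$ and $H_0\supset H$ be the completions for $\|\cdot\|$ and $|\cdot|$.

Let $U$ raise each basis vector by one floor, with the following exceptions:
$$Uf_{j,L_j-1}=0,\qquad Uc_{j,L_j-1}=c_{j,0},$$
$$Ue_{j,h_j-1}=f_{j,0},\qquad Ue_{j+1,h_j-1}=e_{j+1,h_j}-f_{j,0}.$$
From one floor to the next, $|\cdot|$ grows by a factor at most $2$, and $\|\cdot\|$ by a factor at most $32$. The terms $\pm f_{j,0}$ define an operator of norm at most $\sqrt5$. So $|U|\leq5$ and $\|U\|\leq35$. Also $UV_j\subset V_j$.

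{\bf Definition of the operator $B$.} We set
$$B=U+\sum_{k\geq1}(Q_k+S_k).$$
The operator $Q_k$ will act only on wheel $k$, with values in $V_{k-1}$. The operator $S_k$ will act only on clocks with index greater than $k$, with values in $V_k$. Their norms are taken as operators from $H_0$ to $H$.

Fix a list in which every finite combination of the symbols $e_{j,i},f_{j,i},c_{j,i}$ with complex rational coefficients occurs infinitely often. Let $z_k$ be its $k$-th entry if this lies in $V_{k-1}$, and $0$ otherwise. Put $L_0=0$ and $\eta_k=72^{-L_k}/8$.

Before step $k$, the operator $B$ is known on $V_{k-1}$ and on clock $k$. Assume inductively that its powers are bounded on $V_{k-1}$. Then
$$\gamma_k=\sup_{n\geq0}\|B^nz_k\|+\sup_{n\geq0}\sum_{i<h_k}\|\pi_{k-1}B^ne_{k,i}\|$$
is finite. It does not depend on $\ell_k$ or $L_k$, because nothing passes from an alarm to another tower. Choose $\ell_k$ so large that
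$$M_k\geq\max\big(2^k\ell_k\gamma_k,\ 2\gamma_k/\eta_{k-1},\ 32^{3k},\ 2M_{k-1}\big),\eqno(6.1)$$
where $M_0=1$. Then choose a power of two $L_k>L_{k-1}$ with $L_k\geq k(h_k+\ell_k)$. Set
$$Q_kc_{k,L_k-1}=z_k,\qquad Q_kc_{k,\ell_k-1}=-B^{\ell_k}z_k,$$
and let $Q_k$ vanish on the other basis vectors. Then $\|Q_k\|\leq\eta_{k-1}$. The vectors
$$p_{k,i}=c_{k,i}+B^iz_k\quad(0\leq i<\ell_k),\qquad p_{k,i}=c_{k,i}\quad(\ell_k\leq i<L_k)$$
satisfy $Bp_{k,i}=p_{k,i+1}$, with $i$ read modulo $L_k$. A high power of $B$ maps clock $k$ and alarm $k$ into $V_{k-1}$. So the powers of $B$ are bounded on $V_k$.

Write $d_m=e_{j,m^2-1}$, where $h_{j-1}<m^2\leq h_j$. Note that $|d_m|\geq m$. Let
$$I_k=\{m\geq m_k:\ m\equiv2^{k-1}\pmod{2^k}\}.$$
These sets are disjoint, and none of them contains two consecutive integers. For $m\in I_k$ put
$$S_kd_m=p_{k,0},\qquad S_kd_{m+1}=-p_{k,2m+1},$$
and let $S_k$ vanish on the other basis vectors. Since $\sum m^{-2}<\infty$, we can take $m_k$ so large that
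$$\|S_k\|\leq\eta_k,\qquad m_k^2>h_k,\qquad m_k\geq\max_i\|p_{k,i}\|.$$
This completes step $k$. The resulting operator satisfies $|B|\leq6$ on $H_0$ and $\|B\|\leq36$ on $H$.

We have $B^t-U^t=\sum_{s<t}U^{t-1-s}(B-U)B^s$. Only $S_k$ with $k\geq j$ and $Q_k$ with $k>j$ contribute to block $j$ in this sum. Hence
$$\|(\pi_j-\pi_{j-1})(B^t-U^t)\|\leq4\eta_j\,t\,36^t\leq1,\qquad0\leq t\leq L_j.\eqno(6.2)$$

{\bf A frequently hypercyclic vector.} Let $x=\sum_je_{j,0}\in H$. Along its orbit the two contributions to each alarm cancel. By induction on $n$,
$$B^nx=\sum_{j:\,h_j>n}e_{j,n}+q_n.\eqno(6.3)$$
Here $q_n=p_{k,n-m^2}$ if $m^2\leq n<(m+1)^2$ with $m\in I_k$, and $q_n=0$ if there are no such $m,k$.

Fix $k$. Consider the times $n$ such that
$$m^2\leq n\leq m^2+m,\quad m\in I_k,\qquad L_k\mid n-m^2,\qquad\theta_j(n)\leq j,$$
where $h_{j-1}\leq n<h_j$. The numbers $L_k$ and $10j+1$ are coprime, and $j=O(\sqrt{\log m})$. So each large $m\in I_k$ gives at least $m/(20L_k)$ such times. They form a set of positive lower density.

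At these times the sum over the clocks in (6.3) has norm at most
$$\sum_{i\geq j}(2^{-i}+32^{-i})+\sum_{s>m}s\,2^{1-s}\to0.$$
Thus $B^nx\to z_k+c_{k,0}$ along this set. Since $\|c_{k,0}\|=2^{-k}$, these limits are dense in $H$. So $B$ is frequently hypercyclic on $H$.

\medskip
{\bf Lemma 3.} {\it Let $y\in H$, and suppose that $\mathcal N=\{t\geq0:\|B^ty\|\leq R\}$ has positive lower density. Then there is a series $a(z)=\sum_{i\geq0}a_iz^i$ with $a_i=O(8^{-i})$ such that
$$\sup_{n\geq0}\big|\xi\big(B^n(y-a(B)x)\big)\big|<\infty$$
for every coordinate functional $\xi$.}

\medskip
Since $|B|\leq6$, the series $a(B)$ defines a bounded operator on $H_0$.

Proof. Put $K=R+\|y\|$. By (6.2),
$$\|(\pi_j-\pi_{j-1})U^ty\|\leq K,\qquad t\in\mathcal N,\quad t\leq L_j.\eqno(6.4)$$
Let $y_{j,i}$ be the coefficient of $y$ at $e_{j,i}$. Throughout, $j$ is sufficiently large. In particular, $\mathcal N\cap[0,L_j)$ has more than $h_j+\ell_j$ elements.

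{\it The wheels are almost empty.} For each $i$ there is $t\in\mathcal N\cap[0,L_j)$ with $\|U^tc_{j,i}\|=M_j$. By (6.4), the coefficient of $y$ at $c_{j,i}$ has modulus at most $K/M_j$.

{\it The clocks almost agree.} Take $t\in\mathcal N\cap[h_j+\ell_j,L_j)$. For $i<h_j$, the coefficient of $U^ty$ at $f_{j,t-h_j+i}$ is $y_{j,i}-y_{j+1,i}$, and this basis vector has norm $M_j$. So $|y_{j,i}-y_{j+1,i}|\leq K/M_j$. Hence the limits $a_i=\lim_jy_{j,i}$ exist, and
$$|y_{j,i}-a_i|\leq2K/M_j,\qquad i<h_j.\eqno(6.5)$$

{\it Repulsion.} If $a=0$, the decay of the coefficients is trivial. Otherwise fix $i_0$ with $a_{i_0}\neq0$. Since $h_{j-1}/h_j\to0$, there is $t\in\mathcal N\cap[h_{j-1},h_j/2)$. By (6.4),
$$|y_{j,i}|\,32^{\theta_j(t+i)-2j}\leq K,\qquad i<h_j/2.$$
For $i=i_0$ this forces $\theta_j(t+i_0)\leq3j$. If $5j\leq i-i_0<5j+5$, it follows that $\theta_j(t+i)\geq5j$, so $|y_{j,i}|\leq K32^{-3j}$. By (6.1) and (6.5), $|a_i|\leq3K\,8^{-5j}$. Every large $i$ is covered by some $j$, so $a_i=O(8^{-i})$.

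{\it The remainder.} By (6.3),
$$y-a(B)x=v-\sum_ia_iq_i,\qquad v=y-\sum_j\sum_{i<h_j}a_ie_{j,i}\in H_0.$$
The vector $\sum a_iq_i$ has a bounded orbit, because $\sup_n\|B^nq_i\|\leq i$ by the choice of $m_k$.

Let $v_j$ be the part of $v$ in block $j$. Each $v_j$ has a bounded orbit. For large $j$ we estimate $\pi_{j-1}B^nv_j$. The alarm contributes nothing, and by (6.5) the clock contributes at most $2K\gamma_j/M_j$. For the wheel, $B^nc_{j,i}=p_{j,i+n}-B^{n+i}z_j$ if $i<\ell_j$, and $B^nc_{j,i}=p_{j,i+n}$ otherwise. Hence $\sum_i\|\pi_{j-1}B^nc_{j,i}\|\leq2\ell_j\gamma_j$. Altogether,
$$\sup_n\|\pi_{j-1}B^nv_j\|\leq4K\ell_j\gamma_j/M_j\leq4K\,2^{-j}.$$
A fixed coordinate functional satisfies $\xi=\xi\circ\pi_{j-1}$ for large $j$. So $\xi(B^nv)=\sum_j\xi(B^nv_j)$ is bounded in $n$. The lemma is proved.

\medskip
{\bf Completion of the proof.} Suppose that the orbit of $(y,y')$ is dense in $H\oplus H$ and visits some ball with positive lower density. Lemma 3 gives series $a$ and $b$ for $y$ and $y'$. If $a=0$, then the coordinates of $B^ny$ are bounded, which contradicts density. So $a_{i_0}\neq0$ for some $i_0$.

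Take $j$ with $L_j>i_0$, and let $\xi$ be the coefficient at $f_{j,i_0}$. The linear functional
$$\Lambda(u,u')=\xi\big(b(B)u-a(B)u'\big)$$
is continuous on $H\oplus H$. It is nonzero, since $\Lambda(0,f_{j,0})=-a_{i_0}$. The operators $a(B)$ and $b(B)$ commute on $H_0$, so
$$\Lambda(B^ny,B^ny')=\sum_ib_i\,\xi\big(B^{n+i}(y-a(B)x)\big)-\sum_ia_i\,\xi\big(B^{n+i}(y'-b(B)x)\big).$$
By Lemma 3 this is bounded in $n$. A nonzero continuous linear functional cannot be bounded on a dense set. This contradiction proves Theorem 3.

\section{Questions}

\ \ \ 1. Can the norms $\|A^n\|$ of a mixing Hilbert space operator without eigenvalues grow arbitrarily slowly?

\medskip
2. Theorem 2 gives no information on moments. Which automorphisms have a Hilbert space model without eigenvalues in which $\int\|u\|^pd\nu<\infty$ for all $p<2$?

\medskip
3. Can the operator in Theorem 3 be invertible, or have no eigenvalues?

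\end{document}
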